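\documentclass[11pt]{article}
\usepackage[cm]{fullpage}
\usepackage[small]{titlesec}
\usepackage{amsmath,amsfonts}

\newcommand{\de}{\partial}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\ddb}{\sqrt{-1}\partial\overline{\partial}}
\newcommand{\tr}[2]{\mathrm{tr}_{#1}{#2}}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newenvironment{proof}[1][Proof]{\begin{trivlist}
\item[\hskip \labelsep {\bfseries #1}]}{\end{trivlist}}

\begin{document}

\centerline{\bf \large Sharp estimates for the complex Monge-Amp\`ere equation}
\smallskip
\centerline{\bf \large on Hermitian manifolds}
\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
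We prove \emph{a priori} estimates for the complex Monge-Amp\`ere equation on any compact Hermitian manifold: in $W^{2,p}$ for all $p$ when the positive density is continuous, in $C^2$ when it is Dini continuous, and in $C^{2,\alpha}$ when it is $C^\alpha$. The metric enters only through a lower bound and its $C^{1,1-2/n}$ norm (its Lipschitz norm when $n=2$). Examples show that this exponent and the Dini condition are both optimal. For densities which are only bounded above and below, we prove a $W^{2,1+\ve}$ estimate on all Hermitian surfaces and all K\"ahler manifolds.
\end{abstract}

\section{Introduction}

Let $M$ be a compact connected complex manifold of dimension $n\ge 2$, and let $\omega=\sqrt{-1}\sum g_{i\ov j}\,dz^i\wedge d\ov{z^j}$ be a Hermitian metric on $M$. Given a real function $F$, we study the equation
\begin{equation}\label{ma}
(\omega+\ddb\vp)^n=e^F\omega^n,\qquad \omega+\ddb\vp>0,\qquad \sup_M\vp=0.
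\end{equation}
Yau \cite{Y} proved $C^\infty$ \emph{a priori} estimates for (\ref{ma}) when $\omega$ is K\"ahler. Cherrier \cite{Ch} and, by a different method, Tosatti-Weinkove \cite{TW1} proved them when $n=2$ or $\omega$ is balanced. These restrictions were removed in \cite{TW2}. In all these works the second order estimate involves two derivatives of $F$ and two derivatives of $\omega$. Our aim is to determine how much of this regularity is needed.

Chen-He \cite{CH} showed that $F\in W^{1,p}$ with $p>2n$ is enough in the K\"ahler case, and Chu \cite{Chu1} extended this to some Hermitian manifolds. Chen-Cheng obtained a gradient estimate on K\"ahler manifolds under a square-Dini condition on $F$, and conjectured that a $C^\alpha$ bound on $F$ implies a $C^{2,\alpha}$ bound on $\vp$ (see the account in \cite{LWZ}). The conjecture was recently proved by Li-Wang-Zheng \cite{LWZ}. Jin-Liu-Zhang \cite{JLZ} then proved it on all compact Hermitian manifolds, and also for complex Hessian equations. Both papers use an auxiliary parabolic flow, and both assume that $F$ is H\"older continuous and that $\omega$ is a fixed smooth form.

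For the real Monge-Amp\`ere equation more is known. Strictly convex solutions lie in $W^{2,p}$ for all $p$ if the positive density is continuous \cite{Ca}, and in $C^2$ if it is Dini continuous \cite{JW}. In the complex case, Cheng-Xu \cite{CX} proved an interior $W^{2,p}$ estimate for solutions which are assumed to be close to a smooth one. We prove the global analogues of both real results, with no smallness assumption and with the least possible H\"older regularity of $\omega$.

Fix a smooth Hermitian metric $\omega_0$, which we use to define norms, volumes and the distance $d$. Write $\cC^s=C^{0,s}$ for $0<s\le1$ and $\cC^s=C^{1,s-1}$ for $1<s<2$. A \emph{modulus} is a continuous, nondecreasing, concave function $m$ on $[0,\infty)$ with $m(0)=0$. Our hypotheses, for a constant $\Lambda$ and a modulus $m$, are
\begin{equation}\label{hyp}
\omega\ge\Lambda^{-1}\omega_0,\qquad \|\omega\|_{\cC^{2-2/n}}\le\Lambda,\qquad |F|\le\Lambda,\qquad |F(x)-F(y)|\le m(d(x,y)).
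\end{equation}
A constant or a modulus is called \emph{uniform} if it depends only on $M,\omega_0,\Lambda,m$ and the exponents in the statement at hand.

\bigskip
\noindent
{\bf Main Theorem} \, \emph{Let $\omega$ and $F$ be smooth and satisfy (\ref{hyp}), and let $\vp$ be a smooth solution of (\ref{ma}).
\begin{enumerate}
\item[(a)] For every $p<\infty$ there is a uniform bound on $\|\vp\|_{W^{2,p}}$.
\item[(b)] If $\int_0^1m(s)\,ds/s<\infty$, then there is a uniform bound on $\|\vp\|_{C^2}$, and the second derivatives of $\vp$ have a uniform modulus of continuity.
\item[(c)] If $m(s)=\Lambda s^\alpha$ with $0<\alpha<1$, then there is a uniform bound on $\|\vp\|_{C^{2,\alpha}}$.
\end{enumerate}}
\medskip

To our knowledge (a) and (b) are new even for a fixed K\"ahler metric, as is the gradient bound for continuous $F$ contained in (a). For a fixed smooth $\omega$, part (c) is the theorem of \cite{LWZ,JLZ} for the Monge-Amp\`ere equation, and what is new there is the dependence on $\omega$. The $C^\infty$ estimates of \cite{Ch,TW1,TW2} follow from (c) by differentiating the equation.

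The hypotheses are sharp on every manifold, in the following sense.

\begin{theorem}\label{sharp}
Let $p>n(n-1)$. There are sequences of smooth solutions $(\omega_j,F_j,\vp_j)$ of (\ref{ma}) on $M$ of each of the following kinds.
\begin{enumerate}
\item[(i)] Given $0<s<2-2/n$: the $\omega_j$ are uniformly positive and bounded in $\cC^s$, the $F_j$ are bounded in $C^k$ for every $k$, and $\|\vp_j\|_{W^{2,p}}\to\infty$.
\item[(ii)] The metric $\omega_j$ is independent of $j$, the $F_j$ are bounded in $C^0$, and $\|\vp_j\|_{W^{2,p}}\to\infty$.
\item[(iii)] Given a modulus with $\int_0^1m(s)\,ds/s=\infty$: we have $\omega_j=\omega_0$, (\ref{hyp}) holds with a fixed $\Lambda$, and $\|\vp_j\|_{C^2}\to\infty$.
\end{enumerate}
\end{theorem}

In particular, unlike in linear Schauder theory, $C^\alpha$ bounds on $\omega$ and $F$ do not control $\vp$ in $C^2$. The threshold $2-2/n$ is the exponent of Pogorelov's singular solutions. It is known as the threshold on the regularity of the \emph{solution} in the local theory, by Urbas \cite{U} in the real case and Deng-Hu-Huang-Liu-Sheng-Zhang \cite{DH} in the complex case. There the borderline exponent is excluded, while in the Main Theorem it is allowed.

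The estimates give an existence theorem for rough data.

\bigskip
\noindent
{\bf Corollary 1} \, \emph{Let $\omega$ be a Hermitian metric of class $\cC^{2-2/n}$ and let $F$ be continuous. Then there are a constant $b$ and a function $\vp\in\bigcap_{p<\infty}W^{2,p}(M)$ which solve (\ref{ma}) almost everywhere with $F+b$ in place of $F$. If $F$ is Dini continuous, there is a unique such pair with $\vp\in C^2(M)$. If $F\in C^\alpha(M)$ with $0<\alpha<1$, then this $\vp$ lies in $C^{2,\alpha}(M)$.}
\bigskip

Theorem \ref{sharp}(ii) raises the question of what survives when $F$ is only bounded. For the real equation there is a $W^{2,1+\ve}$ estimate, due to De Philippis-Figalli-Savin \cite{DFS} and Schmidt \cite{Sc}. We prove a complex analogue on surfaces, and in all dimensions under the condition of Guan-Li \cite{GL}, which includes the K\"ahler case.

\begin{theorem}\label{bdd}
Let $\omega$ be a smooth Hermitian metric, and assume that either $n=2$ or $\de\ov\de\omega=\de\ov\de\omega^2=0$. For every $\Lambda$ there are $\ve>0$ and $C$, depending only on $(M,\omega)$ and $\Lambda$, such that every smooth solution of (\ref{ma}) with $|F|\le\Lambda$ satisfies $\|\vp\|_{W^{2,1+\ve}}\le C$.
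\end{theorem}

We do not know whether Theorem \ref{bdd} holds for all Hermitian metrics when $n>2$. The assumption is used only in (\ref{mass}).

We now describe the proofs and their sources. In Section \ref{szero} we show that $\vp$ is bounded and equicontinuous, by the method of B\l ocki \cite{Bl}. In Section \ref{ssecond} we apply the maximum principle to a weighted second difference of $\vp$ at three collinear points. Arguments of this type go back to Korevaar \cite{Ko} and Ishii-Lions \cite{IL}. Hung-Liu-Trudinger \cite{HLT} recently used a three-point maximum principle for the real Monge-Amp\`ere and quadratic Hessian equations with Dini data, and a two-point argument for H\"older estimates on K\"ahler manifolds has been announced by McCleerey (see \cite{HZ}). In our argument each of the three points may slide along the line, and this produces a gain which is strong enough to reach the Dini condition. The weight is Yau's $e^{-A\vp}$. We cancel its gradient by a complex dilation of the segment, in the spirit of the Kiselman-Legendre transform in \cite{De}. Taking $A$ large makes the error from the metric small at the borderline exponent.

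In Section \ref{ssob} we prove the $W^{2,p}$ estimate by comparing the Monge-Amp\`ere masses of semiconcave envelopes of $\vp$. Section \ref{sproof} completes the proofs of the Main Theorem and Corollary 1 by standard methods. Theorems \ref{sharp} and \ref{bdd} are proved in Sections \ref{sex} and \ref{sbdd}.

\section{The zeroth order estimate}\label{szero}

Fix finitely many holomorphic charts, each of which identifies an open subset of $M$ with a neighborhood of $\ov B_3\subset\mathbb C^n$, such that the balls $B_{1/2}$ cover $M$. In a chart, $\nabla$ and $\nabla^2$ denote the Euclidean gradient and real Hessian. For a Hermitian matrix $H$ we write $H[\xi]=\sum H_{i\ov j}\xi^i\ov{\xi^j}$. Put $g'_{i\ov j}=g_{i\ov j}+\vp_{i\ov j}$, so that (\ref{ma}) reads
$$\log\det g'=f:=F+\log\det g.$$
Replacing $m(s)$ by $m(s)+s$, we may assume that $m(s)\ge s$. By (\ref{hyp}) there are uniform constants $\kappa\in(0,1)$ and $C$ such that on $\ov B_3$
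\begin{equation}\label{loc}
g\ge3\kappa I,\qquad |g|+|\nabla g|+|f|\le C,\qquad |f(x)-f(y)|\le Cm(|x-y|),
\end{equation}
and, for $p,q\ge0$ with $p+q=1$,
\begin{equation}\label{loc2}
|pg(x)+qg(y)-g(px+qy)|\le C|x-y|^{2-2/n}.
\end{equation}
The letters $C$ and $c$ denote positive uniform constants which may change at each occurrence.

\begin{theorem}\label{tzero}
There are a uniform constant $C$ and a uniform modulus $\mu$, with $\mu(s)\ge s$, such that $|\vp|\le C$ and $|\vp(x)-\vp(y)|\le\mu(|x-y|)$ on $\ov B_3$ in every chart. They do not depend on $m$.
\end{theorem}

This is well known for a fixed smooth metric. We give the proof because we need it to be uniform in $\omega$.

\begin{proof}
Let $\ve>0$, and let $w\in C^\infty(M)$ satisfy $g+(w_{i\ov j})\ge\ve I$ in every chart. We claim that
\begin{equation}\label{abp}
\mathrm{Vol}\,\{\vp-w\le\min_M(\vp-w)+\ve\}\ge c\,\ve^{2n}.
\end{equation}
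Suppose the minimum is attained at $x_0\in B_{1/2}$, and put $v=\vp-w+\ve|x-x_0|^2$. If $|\xi|<\ve$, then $v-\xi\cdot(x-x_0)$ attains its minimum over $\ov B_1(x_0)$ at an interior point. There $\nabla v=\xi$, $\nabla^2v\ge0$ and $v\le v(x_0)+\ve$. At such a point $0\le(v_{i\ov j})\le g'$, so $\det\nabla^2v\le4^n(\det v_{i\ov j})^2\le C$. The area formula for $\nabla v$ now gives (\ref{abp}).

The functions with $\sup_M\vp=0$ and $\ddb\vp\ge-C\omega_0$ form a precompact subset of $L^1(M)$. Hence (\ref{abp}) with $w=0$ and $\ve=\kappa$ gives $|\vp|\le C$.

Next take any sequence of solutions $(\omega_j,F_j,\vp_j)$ satisfying the first three bounds in (\ref{hyp}). After passing to a subsequence, $\omega_j$ converges uniformly and $\vp_j$ converges in $L^1$. Given $\ve\in(0,1)$, we have $g_j-(1-\ve)g_k\ge\kappa\ve I$ for large $j,k$. So (\ref{abp}) applies to $\vp_j$ with $w=(1-\ve)\vp_k$ and with $\kappa\ve$ in place of $\ve$. It gives
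$$\min_M(\vp_j-\vp_k)\ge-C\ve-C\ve^{-2n}\|\vp_j-\vp_k\|_{L^1}.$$
Thus $\vp_j$ is Cauchy in $C^0$. The family of all solutions is therefore precompact in $C^0$, and hence equicontinuous. Q.E.D.
\end{proof}

\section{The second order estimate}\label{ssecond}

The goal of this section is the following theorem.

\begin{theorem}\label{tsecond}
Assume (\ref{hyp}). For every $\beta\in(0,1)$ there is a uniform bound on $\|\vp\|_{C^{1,\beta}}$. If $\int_0^1m(s)\,ds/s<\infty$, there is a uniform bound on $\|\vp\|_{C^2}$.
\end{theorem}

A \emph{triple} consists of a chart, a point $z\in\ov B_2$, a vector $h\in\mathbb C^n$ with $0<|h|\le1$, and a number $p\in(0,1)$. To a triple we attach
$$q=1-p,\qquad x=z+qh,\qquad y=z-ph,\qquad \sigma=pq|h|^2,\qquad S=p\vp(x)+q\vp(y)-\vp(z).$$
We call $x,y$ the end points and $z=px+qy$ the middle point.

Let $\delta:(0,1]\to(0,1/4]$ be smooth and nondecreasing, with $\inf\delta>0$. Define
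$$k(\sigma)=\exp\int_\sigma^1\frac{\delta(s)}s\,ds,\qquad\theta(\sigma)=\sigma k(\sigma).$$
Then $k$ is decreasing, $k\ge1$, $k(0+)=\infty$, and $k(\tau\sigma)\le\tau^{-1/4}k(\sigma)$ for $0<\tau\le1$. Moreover
\begin{equation}\label{theta}
\theta'=(1-\delta)k,\qquad\theta''\le-\frac{3\delta k}{4\sigma},\qquad t\mapsto\log\theta(e^t)\ \textrm{ is concave}.
\end{equation}
For a constant $A\ge1$, put $\psi(z)=\vp(z)+\kappa|z|^2$ in each chart, and let
$$N=\sup\ e^{-A\psi(z)}\frac{S}{\theta(\sigma)},$$
where the supremum is over all triples. Since $\vp$ is smooth, $S/\sigma$ is bounded, so the quotient tends to zero as $\sigma\to0$. Hence the supremum is attained if it is positive. Let $L$ be $1$ plus the maximum of $|\nabla\vp|$ over all the balls $\ov B_3$.

In this section the constants $C,c$ are independent of $A$ and $\delta$, while $C_A$ may depend on $A$ but not on $\delta$. We write $o(1)$ for a quantity which tends to zero as $N\to\infty$, at a rate that depends only on $A$ and the uniform data. The phrase ``$N$ is large'' is meant in the same sense.

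\begin{proposition}\label{key}
There are uniform constants $A_0$ and $C_1$ with the following property. If $A\ge A_0$ and $N$ is large, then a maximizing triple satisfies $L|h|=o(1)$ and, with $K=S/\sigma$,
\begin{equation}\label{keyineq}
\delta\left(\frac{|h|^2}{128}\right)\le C_1m(|h|)+C_1\min\left\{A^{1-n},\,|h|^{2-2/n}K^{n-1}\right\}+C_AL|h|.
\end{equation}
\end{proposition}

\begin{proof}
Put $W=Ne^{A\psi}$. Every triple satisfies
\begin{equation}\label{max}
S\le W(z)\theta(\sigma).
\end{equation}
Fix a triple for which equality holds. Then $K=W(z)k(\sigma)\ge N/C_A$. Write
$$\eta=L|h|,\qquad e=h/|h|,\qquad a=q|h|,\qquad b=p|h|,\qquad u(s)=\vp(z+se).$$
Thus $x=z+ae$, $y=z-be$ and $\sigma=ab$. Exchanging $x$ and $y$ if necessary, we assume $a\le b$.

\medskip\noindent
{\it Step 1. The gradient is small compared with $\sqrt K$.} \
Let $z_0\in\ov B_1$ in any chart, let $e_0$ be a unit vector, and put $R(s)=(\vp(z_0+se_0)-\vp(z_0))/s$. By (\ref{max}) with $p=1/2$, we have $R(s)-R(s/2)\le C_ANsk(s^2)$ for $0<s\le1$. Summing over $s,s/2,s/4,\ldots$ gives
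\begin{equation}\label{taylor}
\vp(z_0+se_0)-\vp(z_0)-s\nabla\vp(z_0)\cdot e_0\le C_ANs^2k(s^2).
\end{equation}
Since $\mu$ is concave, $K\sigma=S\le p\mu(a)+q\mu(b)\le2\mu(a)\le2\mu(\sqrt\sigma)$. Define $t>0$ by $Kt^2=2\mu(t)$. As $\mu(s)/s^2$ is strictly decreasing, we have $\sqrt\sigma\le t=o(1)$. In particular $Nk(t^2)\le C_AK$. Taking $s=t$ in (\ref{taylor}), with $e_0$ opposite to the gradient, we find
$$|\nabla\vp(z_0)|\le\mu(t)/t+C_AKt\le C_AKt.$$
Hence $L^2/K\le2/K+C_A\mu(t)$. Also $S\le2Lpq|h|$, that is, $K|h|\le2L$. Therefore
\begin{equation}\label{small}
L^2/K=o(1),\qquad S\le\eta\le2L^2/K=o(1).
\end{equation}

\medskip\noindent
{\it Step 2. We have $|z|^2\le3$.} \
Suppose not. The point $z$ lies in the ball $B_{1/2}$ of another chart. In that chart consider the triple which has the same end points in $M$ and the same $p$, and denote its data by tildes. The transition maps are bounded in $C^2$, so $\tilde\sigma\le C\sigma$ and $d(\tilde z,z)\le C\sigma$. The values of $\vp$ at the two middle points thus differ by at most $CL\sigma=o(1)S$. For large $N$ it follows that
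$$\tilde S\ge S/2,\qquad\theta(\tilde\sigma)\le C\theta(\sigma),\qquad\tilde\psi(\tilde z)\le\psi(z)-\kappa.$$
Then $N\ge Ne^{\kappa A}/(2C)$, which is false if $A_0$ is large.

\medskip\noindent
{\it Step 3. The case $b\ge32a$.} \
For any triple on our line, $S/\sigma$ is the second divided difference of $u$ at its three points. Divided differences satisfy
$$2u[-b,0,a]=u[-b,-b/2,a]+u[-b/2,0,a].$$
By Step 2 we may apply (\ref{max}) to both terms on the right. This gives
$$2k(\sigma)\le e^{C_A\eta}k(b^2/4)+k(\sigma/2).$$
Let $\delta_1=\delta(b^2/32)$. Since $\sigma\le b^2/32$ and $\delta$ is nondecreasing, we have $k(b^2/4)\le8^{-\delta_1}k(\sigma)$ and $k(\sigma/2)\le2^{\delta_1}k(\sigma)$. By convexity, $8^{-s}+2^s\le2-s/2$ on $[0,1/4]$. Hence $\delta_1\le C_A\eta$, and (\ref{keyineq}) follows because $b\ge|h|/2$.

From now on we assume $b<32a$, so that $p,q\ge1/33$ and $\sigma\ge|h|^2/128$. It suffices to bound $\delta(\sigma)$ by the right side of (\ref{keyineq}).

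\medskip\noindent
{\it Step 4. Real variations.} \
With $p$ fixed, the function $G(z,h)=W(z)\theta(pq|h|^2)-S$ has an interior minimum at our triple. Let $\cH$ be its real Hessian there. It is a nonnegative quadratic form on $\mathbb C^n\times\mathbb C^n$. Since $\theta''\le0$ and $W\theta'\le K$,
$$\cH(0,w)+\cH(0,\sqrt{-1}w)\le4pq\Big(K|w|^2-q\,(g'-g)(x)[w]-p\,(g'-g)(y)[w]\Big).$$
Both terms on the left are nonnegative and $g'>0$. Consequently
\begin{equation}\label{upper}
g'(x)\le CKI,\qquad g'(y)\le CKI,\qquad\cH(0,w)\le CK|w|^2.
\end{equation}

We now slide the three points along the line, one at a time, allowing $p$ to change. By (\ref{max}), each of the functions
$$W(z)\frac{s+b}{b}\theta(sb)-u(s),\qquad W(z)\frac{s+a}{a}\theta(sa)-u(-s),\qquad W(z+se)\,\theta\big((a-s)(b+s)\big)+u(s)$$
is locally touched from below by an affine function of $s$, at $s=a$, $s=b$ and $s=0$ respectively. So their second derivatives at these points are nonnegative. Writing $W_e,W_{ee}$ for derivatives in the direction $e$, and using $|W_e|\le C_ALW$, we obtain
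\begin{gather*}
u''(a)\le W\big(2\theta'+b(a+b)\theta''\big),\qquad u''(-b)\le W\big(2\theta'+a(a+b)\theta''\big),\\
u''(0)+W_{ee}\theta\ge2W\theta'-2W_e\theta'(a-b)-W\theta''(a-b)^2\ge2W\theta'-C_AK\eta.
\end{gather*}
Recall that $p=b/(a+b)$, $q=a/(a+b)$ and $a^2+b^2\ge2\sigma$. Together with (\ref{theta}), these inequalities give
\begin{equation}\label{gain}
\begin{split}
\cH(e,0)&=W_{ee}\theta+u''(0)-pu''(a)-qu''(-b)\\
&\ge-W\theta''(a^2+b^2)-C_AK\eta\ \ge\ K(\delta(\sigma)-C_A\eta).
\end{split}
\end{equation}

\medskip\noindent
{\it Step 5. Complex variations.} \
Define a complex linear form by
$$\ell(\xi)=-\frac{A}{1-\delta(\sigma)}\sum_i\psi_i(z)\xi^i,\qquad\textrm{so that}\quad|\ell(\xi)|\le C_AL|\xi|.$$
For $\xi\in\mathbb C^n$ consider the curve $\zeta\mapsto(z+\zeta\xi,(1+\zeta\ell(\xi))h)$, where $\zeta\in\mathbb C$ is small. Let $P[\xi]$ be the value of $\de_\zeta\de_{\ov\zeta}G$ along this curve at $\zeta=0$. Then $P$ is a nonnegative Hermitian form. From $\cH\ge0$, (\ref{upper}) and (\ref{gain}) we get
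\begin{equation}\label{P}
4P[e]\ge\cH(e,\ell(e)h)\ge\tfrac12\cH(e,0)-\cH(0,\ell(e)h)\ge\tfrac12K(\delta(\sigma)-C_A\eta).
\end{equation}

Next we bound $P$ from above. Along the curve,
$$\log(W\theta)=\log N+A\psi(z+\zeta\xi)+\log\theta\big(\sigma|1+\zeta\ell(\xi)|^2\big).$$
The first derivatives of this function vanish at $\zeta=0$, by the choice of $\ell$. By (\ref{theta}) its last term is a concave function of the harmonic function $\log|1+\zeta\ell(\xi)|^2$, and so is superharmonic. Since $W\theta=S$ at $\zeta=0$, we obtain there
\begin{equation}\label{weight}
\de_\zeta\de_{\ov\zeta}(W\theta)\le AS\sum\psi_{i\ov j}\xi^i\ov{\xi^j}\le AS\big(g'(z)[\xi]-2\kappa|\xi|^2\big).
\end{equation}
The end points are affine functions of $\zeta$, with velocities $V_x\xi=\xi+q\ell(\xi)h$ and $V_y\xi=\xi-p\ell(\xi)h$. Hence $\de_\zeta\de_{\ov\zeta}S=(\hat g-g'(z)-E)[\xi]$, where
$$\hat g[\xi]=p\,g'(x)[V_x\xi]+q\,g'(y)[V_y\xi],\qquad E[\xi]=p\,g(x)[V_x\xi]+q\,g(y)[V_y\xi]-g(z)[\xi].$$
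The terms of $E$ of first order in $\ell$ add up to $2pq\,\mathrm{Re}\sum(g(x)-g(y))_{i\ov j}\xi^i\ov{\ell(\xi)h^j}$. So (\ref{loc}) and (\ref{loc2}) give
$$E\le\big(C|h|^{2-2/n}+C_AL^2|h|^2\big)I.$$
Since $S\ge K|h|^2/128$, (\ref{small}) shows that $C_AL^2|h|^2\le\kappa AS$ for large $N$. Combining this with (\ref{weight}), we arrive at
\begin{equation}\label{matrix}
\hat g+P\le(1+AS)g'(z)+\big(C|h|^{2-2/n}-\kappa AS\big)I.
\end{equation}

\medskip\noindent
{\it Step 6. Determinants.} \
The maps $V_x$ and $V_y$ differ from the identity by at most $C_A\eta=o(1)$. The equation, the concavity of $\log\det$ and (\ref{upper}) give
\begin{equation}\label{hatg}
\log\det\hat g\ge f(z)-Cm(|h|)-C_A\eta,\qquad cK^{1-n}I\le\hat g\le CKI.
\end{equation}
Here the lower bound on $\hat g$ follows from the other two bounds. If the last term of (\ref{matrix}) is positive, then $|h|^{2/n}\le C/(AK)$, and so
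$$|h|^{2-2/n}=\big(|h|^{2/n}\big)^{n-1}\le C(AK)^{1-n}.$$
In every case, therefore, that term is at most $\rho\,\hat g$, where $\rho=C\min\{A^{1-n},|h|^{2-2/n}K^{n-1}\}$. We take $A_0$ so large that $\rho\le1/2$. Then
$$(1-\rho)^n\left(1+\frac{P[e]}{\hat g[e]}\right)\det\hat g\le\det\big((1-\rho)\hat g+P\big)\le(1+AS)^ne^{f(z)}.$$
Taking logarithms and using (\ref{small}), (\ref{P}) and (\ref{hatg}), we find
$$\log\big(1+c\,(\delta(\sigma)-C_A\eta)_+\big)\le Cm(|h|)+C\rho+C_A\eta.$$
As $\delta\le1/4$, this proves (\ref{keyineq}). Q.E.D.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tsecond}]
We may assume $\beta\ge1/2$. Take $\delta$ to be the constant $(1-\beta)/2$, and fix $A\ge A_0$ with $C_1A^{1-n}\le\delta/2$. Since $|h|\le L|h|=o(1)$, the inequality (\ref{keyineq}) fails for large $N$. Thus $N\le C$, and as in (\ref{taylor}),
$$w(v):=\vp(z_0+v)-\vp(z_0)-\nabla\vp(z_0)\cdot v\le C|v|^{1+\beta}\qquad\textrm{for }z_0,v\in\ov B_1.$$
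The function $w+C|v|^2$ is subharmonic and vanishes at the origin, so its mean over $B_r$ is nonnegative. Hence the mean of $|w|$ over $B_r$ is at most $Cr^{1+\beta}$. Let $z_0,z_1\in B_1$ be at distance $r\le1/2$. The difference of the two tangent affine functions of $\vp$ then has mean absolute value at most $Cr^{1+\beta}$ on $B_r(z_0)$. So $|\nabla\vp(z_0)-\nabla\vp(z_1)|\le Cr^\beta$, which proves the first assertion.

Now assume the Dini condition, and take $A=A_0$. The first assertion with $\beta=1-1/(2n)$ gives $L\le C$, and $S/\sigma\le C|h|^{-1/(2n)}$ for every triple. So, for any choice of $\delta$, (\ref{keyineq}) implies
\begin{equation}\label{dini}
\delta(|h|^2/128)\le m_1(|h|),\qquad\textrm{where }m_1(s)=C\big(m(s)+s^{1/2}\big).
\end{equation}
Choose a smooth nondecreasing $\delta_*:(0,1]\to(0,1/8]$, depending only on $m_1$, such that $\int_0^1\delta_*(s)\,ds/s<\infty$ and $\delta_*(s^2/128)\ge m_1(s)$ for small $s$. Apply Proposition \ref{key} with $\delta=\delta_*+\ve$, where $0<\ve<1/8$. Since (\ref{dini}) fails for small $|h|$, we get $N\le C$ with $C$ independent of $\ve$. Hence $S\le C\sigma^{1-\ve}$ for every triple. Letting $\ve\to0$ and then $h\to0$ gives $\nabla^2\vp\le CI$ on $B_2$. The trace of $\nabla^2\vp$ is bounded below because $g'>0$, so $|\nabla^2\vp|\le C$. Q.E.D.
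\end{proof}

\section{The $W^{2,p}$ estimate}\label{ssob}

We now upgrade the $C^{1,\beta}$ estimate to part (a) of the Main Theorem.

\begin{theorem}\label{tsob}
Assume (\ref{hyp}). For every $p>n$ there is a uniform bound on $\|\vp\|_{W^{2,p}}$.
\end{theorem}

\begin{proof}
Constants written $C_n$ depend only on $n$. Let $\ve>0$ be small, to be chosen in terms of $n$ and $p$, and fix $\beta\in(0,1)$ with $\beta/(1-\beta)\ge p+n$. Choose a uniform $r\le1/8$ such that, in each chart and for each $x_0\in B_{1/2}$, we have $|f-f(x_0)|\le\ve$ on $B_{3r}(x_0)$. Fix such a point and put $f_0=f(x_0)$. Let $u$ be the product of $\vp$ with a fixed cutoff function which equals $1$ on $B_1$ and is supported in $B_2$. By Theorem \ref{tsecond}, $\|u\|_{C^{1,\beta}(\mathbb C^n)}\le C$.

Let $K\ge K_0$, where $K_0$ is a large uniform constant. Define $u_K$ by requiring that $u_K-K|x|^2$ be the least concave majorant of $u-K|x|^2$ on $\mathbb C^n$. Then $u\le u_{2K}\le u_K$. Put $\Omega_K=\{u_K>u\}$. We will show that these sets shrink rapidly as $K$ grows.

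We first check that $u_K$ is almost a subsolution, by the usual argument for convex envelopes (compare \cite{ALL}). For each $z$, Carath\'eodory's theorem gives finitely many points $x_i$ and weights $t_i>0$, with $\sum t_i=1$ and $\sum t_ix_i=z$, such that
\begin{equation}\label{env}
u_K(z+v)\ge\sum t_i\big(u(x_i+v)-K|x_i-z|^2\big)\quad\textrm{for all }v,\ \textrm{ with equality at }v=0.
\end{equation}
Thus $u_K$ is semiconvex as well as semiconcave, and so is of class $C^{1,1}$. The tangent plane of the concave majorant at $z$ touches $u-K|x|^2$ from above at every $x_i$. Hence $\nabla^2u(x_i)\le2KI$, and $\nabla u(x_i)-2Kx_i$ is independent of $i$. The latter gives $K|x_i-x_j|\le C|x_i-x_j|^\beta$, so $|x_i-z|\le CK^{-1/(1-\beta)}$. By (\ref{env}), $\nabla u_K(z)=\sum t_i\nabla u(x_i)$. It follows that
\begin{equation}\label{close}
|x_i-z|\le CK^{-p-n},\qquad\|u_K-u\|_{C^1}\le CK^{-p-n}.
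\end{equation}
Put $g_K=g+((u_K)_{i\ov j})$. For $z\in B_{2r}(x_0)$ the points $x_i$ lie in $B_{3r}(x_0)$. We have $g'(x_i)\le2KI$, and hence $g'(x_i)\ge cK^{1-n}I$ by the equation. By (\ref{env}) and (\ref{close}), for almost every such $z$,
$$g_K(z)\ge\sum t_ig'(x_i)-CK^{-p-n}I\ge(1-CK^{-p-1})\sum t_ig'(x_i).$$
So if $K_0$ is large, then almost everywhere on $B_{2r}(x_0)$,
\begin{equation}\label{sub}
0<g_K\le2KI,\qquad\log\det g_K\ge f_0-2\ve.
\end{equation}

We need two more facts. First, almost everywhere outside $\Omega_K$ we have $\nabla^2u=\nabla^2u_{2K}=\nabla^2u_K\le2KI$. Second, if $z\in\Omega_K$ then the $x_i$ are not all equal to $z$, so the concave majorant is affine on an open segment through $z$. Thus $2K$ is an eigenvalue of $\nabla^2u_K$ almost everywhere on $\Omega_K$. Applying this at the level $2K$, and using $\nabla^2u_K\le2KI$, we see that $w=u_{2K}-u_K$ satisfies
\begin{equation}\label{jump}
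|\nabla^2w|\ge2K\quad\textrm{almost everywhere on }\Omega_{2K}.
\end{equation}

Let $\hat g=(g_K+g_{2K})/2$. On the matrices $0<H\le4KI$, the second derivative of $\log\det$ in a direction $X$ is at most $-|X|^2/(4K)^2$. Hence (\ref{sub}) gives
$$\log\det\hat g\ge f_0-2\ve+\frac{|g_{2K}-g_K|^2}{128K^2}.$$
On the other hand $\log\det g'\le f_0+\ve$. Writing $\Delta_0$ for the Euclidean Laplacian, we deduce that almost everywhere on $B_{2r}(x_0)$,
\begin{equation}\label{point}
\frac{|\Delta_0w|^2}{C_nK^2}\le4\ve\,\mathbf 1_{\Omega_K}+e^{2\ve-f_0}(\det\hat g-\det g').
\end{equation}
Indeed, on $\Omega_K$ this follows from the two preceding bounds, and outside $\Omega_K$ both sides vanish.

The last term of (\ref{point}) has very small integral. Let $0\le\zeta\le1$ be a cutoff function which equals $1$ on $B_r(x_0)$ and is supported in $B_{2r}(x_0)$. Let $\hat\omega,\omega'$ be the forms of $\hat g,g'$, and let $v=(u_K+u_{2K})/2-u$. Then
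$$\hat\omega^n-\omega'^n=\ddb v\wedge T,\qquad T=\sum_{j=0}^{n-1}\hat\omega^j\wedge\omega'^{\,n-1-j}.$$
Since $d\hat\omega=d\omega'=d\omega$ is bounded, $|T|+|dT|\le C(K+|\nabla^2\vp|)^{n-1}$. We integrate by parts once, which is justified by mollifying $v$, and use (\ref{close}). This gives
\begin{equation}\label{massloc}
\left|\int\zeta^2(\hat\omega^n-\omega'^n)\right|\le CJK^{-p-1},\qquad\textrm{where }J=1+\|\vp\|_{W^{2,p}(M)}^{n-1}.
\end{equation}

Put $\nu(K)=\int_{\Omega_K}\zeta^2$. The identity $\int|\nabla^2(\zeta w)|^2=\int|\Delta_0(\zeta w)|^2$ implies
$$\int\zeta^2|\nabla^2w|^2\le4\int\zeta^2|\Delta_0w|^2+C\|w\|_{C^1}^2.$$
Combining this with (\ref{close}), (\ref{jump}), (\ref{point}) and (\ref{massloc}), we obtain
$$\nu(2K)\le C_n\ve\,\nu(K)+CJK^{-p-1}.$$
Now fix $\ve$ so that $2^pC_n\ve\le1/2$, and let $K_j=2^jK_0$. The numbers $a_j=K_j^p\nu(K_j)$ satisfy $a_{j+1}\le a_j/2+CJ/K_j$, so $\sum a_j\le CJ$. Almost everywhere on $B_r(x_0)\setminus\Omega_K$ we have $\nabla^2\vp\le2KI$ and $\Delta_0\vp\ge-C$, and hence $|\nabla^2\vp|\le CK$. Therefore $\int_{B_r(x_0)}|\nabla^2\vp|^p\le CJ$. Summing over a finite cover of $M$ gives
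$$\|\vp\|_{W^{2,p}}^p\le C\big(1+\|\vp\|_{W^{2,p}}^{n-1}\big),$$
and the theorem follows since $p>n$. Q.E.D.
\end{proof}

\section{Proofs of the Main Theorem and Corollary 1}\label{sproof}

\begin{proof}[Proof of the Main Theorem]
Part (a) is Theorem \ref{tsob}, and the $C^2$ bound in (b) is contained in Theorem \ref{tsecond}. The rest follows from Caffarelli's perturbation argument \cite[Chapter 8]{CC}, adapted to complex equations as in \cite{WY,TWWY,Chu2}. We recall it to check the dependence of the constants.

We now have $C_2^{-1}I\le g'\le C_2I$ for a uniform $C_2$. Let $\mathcal B$ be the set of Hermitian matrices with eigenvalues in $[(2C_2)^{-1},2C_2]$, and put
$$\Phi(H)=\min_{B\in\mathcal B}\big(\mathrm{tr}(BH)-\log\det B-n\big).$$
Then $\Phi=\log\det$ on $\mathcal B$. Fix $x_0\in B_1$. The operator $\mathcal F(v)=\Phi(g(x_0)+(v_{i\ov j}))-f(x_0)$ is concave and uniformly elliptic as a function of $\nabla^2v$. For $r\le1$ we have $|\mathcal F(\vp)|\le Cm(r)$ on $B_r(x_0)$. Define
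$$E(r)=r^{-2}\min_Q\sup_{B_r(x_0)}|\vp-Q|,$$
where $Q$ runs over the quadratic polynomials with $\mathcal F(Q)=0$. The Taylor polynomial of $\vp$ at $x_0$ is one of these, so $E\le C$.

Let $v$ solve $\mathcal F(v)=0$ in $B_r(x_0)$ with boundary values $\vp$. The comparison principle gives $|v-\vp|\le Cr^2m(r)$. The Evans-Krylov theorem \cite[Theorem 6.6]{CC} bounds the scaled $C^{2,\alpha_0}$ norm of $v-Q$ on $B_{r/2}(x_0)$ by $C\sup|v-Q|$, for a uniform $\alpha_0>0$. Using the Taylor polynomial of $v$ at $x_0$ as a competitor, we get
\begin{equation}\label{iter}
E(\tau r)\le C\tau^{\alpha_0}E(r)+C\tau^{-2}m(r),\qquad0<\tau\le1/4.
\end{equation}
Fix $\tau$ with $C\tau^{\alpha_0}\le1/2$. By the Dini condition, $E(\tau^j)\le e_j$ for a uniform summable sequence $e_j$. The Hessians of the minimizing polynomials at the scales $\tau^j$ and $\tau^{j+1}$ differ by at most $C(e_j+e_{j+1})$, and they converge to $\nabla^2\vp(x_0)$. Comparing the polynomials at two nearby points gives
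\begin{equation}\label{mod}
|\nabla^2\vp(x_0)-\nabla^2\vp(x_1)|\le C\sum_{i\ge j}e_i\qquad\textrm{if }|x_0-x_1|\le\tau^j/2.
\end{equation}
This proves (b).

For (c), apply the Evans-Krylov estimate with $Q$ the Taylor polynomial of $\vp$. By (b), when $r$ is below a uniform threshold, $\nabla^2v$ is so close to $\nabla^2\vp(x_0)$ on $B_{r/2}(x_0)$ that $v$ solves the smooth equation $\log\det(g(x_0)+(v_{i\ov j}))=f(x_0)$ there. For any $Q$, the first derivatives of $v-Q$ then solve a homogeneous linear equation with H\"older coefficients. By the Schauder estimates, (\ref{iter}) holds with $\alpha_0=1$ for such $r$. Choosing $\tau$ with $C\tau\le\tau^\alpha/2$, we may take $e_j=C\tau^{j\alpha}$, and (\ref{mod}) gives (c). Q.E.D.
\end{proof}

\begin{proof}[Proof of Corollary 1]
Choose smooth $\omega_j,F_j$ which converge uniformly to $\omega,F$ and satisfy (\ref{hyp}) with fixed $\Lambda$ and $m$. If $F$ is Dini or H\"older continuous, we may take $m$ of the same type. By \cite{TW2}, equation (\ref{ma}) with smooth data has a smooth solution after a constant is added to $F$. Let $\vp_j,b_j$ be these solutions and constants. Evaluating the equation at the extrema of $\vp_j$ gives $|b_j|\le\sup|F_j|$. By the Main Theorem, along a subsequence $b_j\to b$, and $\vp_j\to\vp$ in $C^1$ and weakly in every $W^{2,p}$. Minors of the Hessian are weakly continuous under this convergence, so the equation passes to the limit. Parts (b) and (c) give the stated regularity.

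Given two $C^2$ solutions, evaluating the equations at the extrema of their difference shows that the constants agree. The difference then solves a homogeneous linear elliptic equation, and it vanishes by the strong maximum principle and the normalization. Q.E.D.
\end{proof}

\section{Sharpness of the hypotheses}\label{sex}

In this section we prove Theorem \ref{sharp}. We ignore the normalization $\sup\vp=0$, which can be restored by adding constants. For (i) and (ii) we start from a quasi-homogeneous function, as X.-J. Wang \cite{W} did for the real equation. For (i) we then move the oscillation of its determinant into the metric.

\begin{proof}[Proof of (i) and (ii)]
Write $z=(z',z_n)$ in a chart. For an integer $k\ge2$ let $a=(n-1+1/k)/n$, so that $1/k<a<1$. For $t\in\mathbb R$ put
$$R=|z'|^2+|z_n|^{2k}+t^2,\qquad u_t=R^a+|z_n|^2R^{a-1/k}.$$
Since $\log R$ is plurisubharmonic in $z$, so are both terms of $u_t$, and
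\begin{equation}\label{Ra}
\ddb R^a\ge a^2R^{a-1}\ddb R.
\end{equation}
The right side is positive definite if $z_n\ne0$. If $z_n=0$ and $R>0$, it is positive in the $z'$ directions, and the second term of $u_t$ contributes $R^{a-1/k}\sqrt{-1}dz_n\wedge d\ov{z_n}$. So $u_t$ is strictly plurisubharmonic wherever $R>0$.

Let $J=\det((u_t)_{i\ov j})$, and let $1/Y$ be the principal minor with indices $i,j<n$. Both $J$ and $Y$ are smooth positive functions of $(z,t)\ne0$. Under the dilations $(z',z_n,t)\mapsto(\lambda z',\lambda^{1/k}z_n,\lambda t)$, the function $u_t$ is homogeneous of degree $2a$. So $J$ has degree $2an-2(n-1)-2/k=0$, and $Y$ has degree
$$s_k=2(n-1)(1-a)=(2-2/n)(1-1/k).$$
In particular $J$ lies between two positive constants. Let $J_0$ be its maximum. Choose $r\in(0,1)$ so that $J_0Y\le1/2$ for $|z|\le r$ and $|t|\le r$. On this set define
$$E=\frac{(J_0-J)Y}{1-J_0Y}\ge0,\qquad\textrm{so that}\qquad J+E/Y=J_0(1+E).$$
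Each derivative in $z$ lowers the degree of a homogeneous function by at most $1$. Hence $|\nabla^jE|\le CR^{(s_k-j)/2}$ for $j=0,1,2$. The function $R^{1/2}$ is Lipschitz, uniformly in $t$. Treating separately the pairs of points with $|x-y|\le cR(x)^{1/2}$ and the remaining pairs, we see that $E$ is bounded in $\cC^{s_k}(B_r)$ independently of $t$.

Take nonnegative cutoff functions $\chi_1,\chi_2$ which equal $1$ on $B_{r/2},B_{2r}$ and are supported in $B_r,B_{3r}$ respectively. Put $\vp_t=\chi_2(u_t-|z|^2)$. Choose a smooth Hermitian metric $\hat\omega$ on $M$ whose matrix equals $I$ on $B_r$ and is at least $I$ on $B_{2r}$. We take it so large outside $B_{2r}$ that $\hat\omega+\ddb\vp_t\ge\omega_0$ there, for all $0\le t\le r$. For $0<t\le r$ define
$$\omega_t=\hat\omega+\chi_1E\sqrt{-1}dz_n\wedge d\ov{z_n},\qquad F_t=\log\frac{(\omega_t+\ddb\vp_t)^n}{\omega_t^n}.$$
The metrics $\omega_t\ge\hat\omega$ are smooth and bounded in $\cC^{s_k}$, and $\omega_t+\ddb\vp_t>0$. On $B_{r/2}$ we have
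$$e^{F_t}=\frac{J+E/Y}{1+E}=J_0.$$
Away from the origin all the forms are smooth and positive up to $t=0$. Hence $F_t$ is bounded in $C^l(M)$ for every $l$.

By (\ref{Ra}), $\Delta_0u_t\ge cR^{a-1}$. At $t=0$, homogeneity shows that $R^{(a-1)p}$ is not integrable near the origin when $p\ge na/(1-a)$. For such $p$, Fatou's lemma gives $\|\vp_t\|_{W^{2,p}}\to\infty$ as $t\to0$. As $k\to\infty$ we have $s_k\to2-2/n$ and $na/(1-a)\to n(n-1)$. Taking $k$ large proves (i).

For (ii), use the same functions $\vp_t$ with the fixed metric $\hat\omega$. The density equals $J$ on $B_r$, so it stays between two positive constants on $M$. Q.E.D.
\end{proof}

\begin{proof}[Proof of (iii)]
The classical example for the Laplacian works. Let $\chi$ be a cutoff function which equals $1$ near $\ov B_{1/2}$ and is supported in $B_1$. Put
$$\vp_j=\ve\sum_{l=0}^jm(2^{-l})\,\chi(2^lz)\,\mathrm{Re}(z_1^2).$$
The complex Hessians of the summands are supported in disjoint annuli. So the complex Hessian $H_j$ of $\vp_j$ satisfies $|H_j|\le C\ve\,m(|z|)$ and $|\nabla H_j|\le C\ve\,m(|z|)/|z|$. Since $m$ is concave, $H_j$ has modulus of continuity $C\ve m$. For small $\ve$, independent of $j$, the function $\vp_j$ therefore solves (\ref{ma}) for $\omega_0$ with a right side $F_j$ satisfying (\ref{hyp}). But $|\nabla^2\vp_j(0)|\ge\ve\sum_{l\le j}m(2^{-l})\to\infty$. Q.E.D.
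\end{proof}

\section{Bounded densities}\label{sbdd}

In this section we prove Theorem \ref{bdd}. Constants now depend only on $(M,\omega)$ and $\Lambda$. We write $\Delta=g^{i\ov j}\de_i\de_{\ov j}$, and functions are integrated and volumes $|\cdot|$ are measured with respect to $\omega^n$. Theorem \ref{tzero} gives $|\vp|\le C$. Since the $C^{1,\beta}$ estimate is no longer available, we replace the envelopes of Section \ref{ssob} by the solution of a global obstacle problem.

\begin{lemma}\label{obst}
Let $\omega$ be any smooth Hermitian metric. For each $K>n+1$ there is $\psi\in\bigcap_{p<\infty}W^{2,p}(M)$, with $\vp\le\psi\le0$, such that $\tilde g=g+(\psi_{i\ov j})$ satisfies almost everywhere
$$\tilde g\ge0\ \textrm{ and }\ 1+\tr g{\tilde g}\le K\ \textrm{ on }M,\qquad1+\tr g{\tilde g}\ge cK\ \textrm{ on }\{\psi>\vp\}.$$
\end{lemma}

\begin{proof}
Let $\vartheta$ be a smooth, concave, nondecreasing function which is negative on $(-\infty,0)$ and zero on $[0,\infty)$. For a constant $A>0$, an integer $j\ge1$ and $t\in[0,1]$, consider
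\begin{equation}\label{pen}
U:=1+n+\Delta\psi=K\exp\big(A\psi+j\vartheta(\psi-t\vp)\big).
\end{equation}
The right side is strictly increasing in $\psi$. The constant $A^{-1}\log((n+1)/K)$ is a subsolution and $0$ is a supersolution. So there is a unique smooth solution, and it lies between these constants. By the implicit function theorem it depends continuously on $t$ in $C^2$. For $t=0$ it is constant.

We claim that if $A$ is large, depending only on $\omega$, then $\tilde g>0$ for all $t$. Otherwise there is a first $t$ at which $\tilde g\ge0$ has a null vector at some point. Choose coordinates centered there in which $g(0)=I$ and $\de_1$ is the null vector. The substitution $z^l\mapsto z^l+\frac12\sum c^l_{ik}z^iz^k$, with $c^l_{ik}$ symmetric in $i,k$, adds $c^l_{ik}$ to $\de_ig_{k\ov l}(0)$. So we can also arrange that $\de_1g_{k\ov l}(0)=0$ for all $k,l$. Since $U=1+\tr g{\tilde g}$, at the origin we then have
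$$U_1=\sum_k\de_k\tilde g_{1\ov k}+O(1),\qquad U_{1\ov1}=\sum_k\de_k\de_{\ov k}\tilde g_{1\ov1}+O(U).$$
Let $\lambda=-U_1(0)/U(0)$ and $X=\de_1+\lambda\sum z^k\de_k$. The function $\tilde g[X]$ is nonnegative and vanishes at the origin. Taking its Euclidean Laplacian there gives
$$0\le\sum_k\de_k\de_{\ov k}\tilde g_{1\ov1}+2\,\mathrm{Re}\Big(\ov\lambda\sum_k\de_k\tilde g_{1\ov k}\Big)+|\lambda|^2(U-1)\le U_{1\ov1}-|\lambda|^2U-|\lambda|^2+C|\lambda|+CU.$$
Hence $(\log U)_{1\ov1}\ge-C_0$, where $C_0$ depends only on $\omega$. On the other hand, at the origin $\psi_{1\ov1}=-1$ and $(\psi-t\vp)_{1\ov1}=-(1+t\vp_{1\ov1})<0$. As $\vartheta'\ge0$ and $\vartheta''\le0$, (\ref{pen}) gives $(\log U)_{1\ov1}\le-A$. Taking $A=C_0+1$ proves the claim.

Let $\psi_j$ be the solution for $t=1$. Then $1\le U\le K$, so a subsequence converges to some $\psi$, uniformly and weakly in every $W^{2,p}$. The limit satisfies $\tilde g\ge0$ and $1+\tr g{\tilde g}\le K$. From $U\ge1$ and $\psi_j\le0$ we get $j\vartheta(\psi_j-\vp)\ge-\log K$, and hence $\psi\ge\vp$. On the open set $\{\psi>\vp\}$, the limit of (\ref{pen}) reads $1+\tr g{\tilde g}=Ke^{A\psi}\ge Ke^{A\inf\vp}$. Q.E.D.
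\end{proof}

\begin{proof}[Proof of Theorem \ref{bdd}]
Put $T=\tr g{g'}$ and $\omega'=\omega+\ddb\vp$. Let $K\ge K_0$, where $K_0$ is a large constant. With $\psi$ as in Lemma \ref{obst}, set $v=\psi-\vp$ and $\Omega=\{v>0\}$. Then $0\le v\le C$, and $\tilde g=g'$ almost everywhere outside $\Omega$. In particular $\{T>K\}\subset\Omega$ up to a null set.

By Gauduchon's theorem \cite{Ga} there is a smooth $\varrho>0$ with $\de\ov\de(\varrho\,\omega^{n-1})=0$. Thus $\int_M\varrho\,\Delta\vp=0$ and $\int_\Omega\varrho\,(\tr g{\tilde g}-T)=\int_M\varrho\,\Delta v=0$. These identities give
\begin{equation}\label{first}
\int_MT\le C,\qquad\int_{\{T>K\}}T\le\int_\Omega T\le CK|\Omega|.
\end{equation}

If $n=2$, then $\de\ov\de(\omega'^{\,n-1})=\de\ov\de\omega$ is bounded. If $\de\ov\de\omega=\de\ov\de\omega^2=0$, then also $\de\omega\wedge\ov\de\omega=0$, and so $\de\ov\de(\omega'^{\,n-1})=0$. In both cases
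\begin{equation}\label{mass}
\int_\Omega(\tr{g'}{\tilde g}-n)\,\omega'^n=n\int_M\ddb v\wedge\omega'^{\,n-1}=n\int_Mv\,\ddb(\omega'^{\,n-1})\le C|\Omega|.
\end{equation}
Since $\tilde g\ge0$ and $g'\le Tg$, we have $\tr{g'}{\tilde g}\ge(\tr g{\tilde g})/T\ge cK/T$ on $\Omega$. Using $|F|\le\Lambda$, we deduce from (\ref{mass}) that $\int_\Omega K/T\le C_3|\Omega|$. By Chebyshev's inequality, $T>K/(2C_3)$ on at least half of $\Omega$. Together with (\ref{first}), this gives
$$\int_{\{T>K\}}T\le CK\,\big|\{T>K/(2C_3)\}\big|\qquad\textrm{for all }K\ge K_0.$$
We conclude as in the proof of Gehring's lemma. For $0<\ve\le1$, multiply by $\ve K^{\ve-1}$ and integrate over $K\ge K_0$ to obtain
$$\int_MT^{1+\ve}-K_0^\ve\int_MT\le C\ve\int_MT^{1+\ve},$$
with $C$ independent of $\ve$. Choosing $\ve$ with $C\ve\le1/2$ bounds $T=n+\Delta\vp$ in $L^{1+\ve}$. The Calder\'on-Zygmund estimate for $\Delta$ then bounds $\vp$ in $W^{2,1+\ve}$. Q.E.D.
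\end{proof}

\end{document}
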